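\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{microtype}
\usepackage{cite}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{boasproblem}{Boas's problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Bergman kernel asymptotics and zeros on $C^2$ domains]
{Bergman Kernel Asymptotics and Zeros on Strictly Pseudoconvex Domains of Class $C^2$}
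\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the off-diagonal asymptotic formula of Fefferman and of
Boutet de Monvel and Sj\"ostrand holds, to leading order, for the Bergman
and Szeg\H{o} kernels of every bounded strictly pseudoconvex domain with
$C^2$ boundary. Both kernels satisfy Calder\'on--Zygmund estimates, and
they depend continuously, up to the boundary, on the domain in the $C^2$
topology. It follows that the Greene--Krantz stability theorem for
zero-free Bergman kernels holds in $C^2$. In particular, a convex domain
with sufficiently pinched principal curvatures is a Lu Qi-Keng domain.
We show that stability fails in $C^{1,\theta}$ for every $\theta<1$.
The estimates also give weak type $(1,1)$ for both projections on $C^2$
domains.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a bounded domain $\Omega\subset\C^n$, let $K_\Omega$ be the
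reproducing kernel of the space $A^2(\Omega)$ of square-integrable
holomorphic functions:
\[
 f(z)=\int_\Omega K_\Omega(z,w)f(w)\,dV(w),\qquad f\in A^2(\Omega).
\]
Bergman's representative coordinates are formed from derivatives of
$\log K_\Omega(z,w)$, so they break down at the zeros of the kernel.
This led Lu \cite{Lu1966} to ask which domains have a zero-free kernel.
They are now known as \emph{Lu Qi-Keng domains}; see the survey
\cite{Boas2000}.

Complete answers are available for some families in which the kernel can
be computed. Deng and Fu \cite{DengFu2026} proved a conjecture of Edholm
and Mathew \cite{EdholmMathew2026}, and deduced that a rational Hartogs
triangle $\{|z_1|^\gamma<|z_2|<1\}$ is a Lu Qi-Keng domain exactly when
$1/\gamma$ is an integer. Fu \cite{Fu2026} extended this to all
$\gamma>0$. In that family, then, every small change of a Lu Qi-Keng
domain creates zeros. Zeros are also generic among domains of holomorphy
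in the Hausdorff topology \cite{Boas1996}, and they occur on strongly
convex domains \cite{BoasFuStraube1999}. Boas concluded his survey by
remarking that it would be surprising to find a simple geometric
condition that rules them out.

The main positive result that does not rest on a formula or on
homogeneity is due to Greene and Krantz
\cite{GreeneKrantz1981,GreeneKrantz1982}. Among smoothly bounded
strictly pseudoconvex domains, those whose kernel is bounded away from
zero form an open set in the $C^\infty$ topology. This leaves open how
many derivatives of the boundary control the zeros. The following
question is \cite[Problem~2]{Boas2000}.

\begin{boasproblem}
Can the Bergman kernel acquire zeros under arbitrarily small $C^1$
perturbations of the ball?
\end{boasproblem}

To exclude zeros one must know the kernel when both variables approach
the boundary. For $C^\infty$ strictly pseudoconvex domains this
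information comes from Kerzman \cite{Kerzman1972}, Fefferman
\cite{Fefferman1974}, and Boutet de Monvel and Sj\"ostrand
\cite{BoutetSjostrand1976}. With finite smoothness, continuity of
$K_\Omega(\cdot,w)$ up to the boundary was proved by Ligocka
\cite{Ligocka1984} for class $C^4$ and by Shi \cite{Shi2023} for class
$C^{3,\theta}$.

Strict pseudoconvexity itself involves only two derivatives. For $C^2$
boundaries, H\"ormander \cite{Hormander1965} found the asymptotics of the
kernel on the diagonal. Lanzani and Stein
\cite{LanzaniStein2012,LanzaniStein2017} proved that the Bergman and
Szeg\H{o} projections of such domains are bounded on $L^p$ for
$1<p<\infty$, by a method that avoids pointwise estimates for the two
kernels. Stockdale and Wagner \cite{StockdaleWagner2022} reached the
endpoint $p=1$ for boundaries of class $C^4$ and $C^3$, respectively.
To our knowledge, even the boundedness of $K_\Omega(\cdot,w)$ for fixed
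$w$ has been open in class $C^2$. We determine the boundary behavior of
both kernels in this class and show that two derivatives are exactly what
the stability theorem requires.

Fix $n\ge2$ and a closed Euclidean ball $X\subset\C^n$. Let $\cR$ be the
set of real $\rho\in C^2(X)$ such that $\rho>0$ on $\partial X$, the set
$\Omega_\rho=\{\rho<0\}$ is nonempty and connected, and, at every zero
$w$ of $\rho$, we have $d\rho(w)\ne0$ and the form
$L_w(v)=\sum\rho_{k\bar l}(w)v_k\ov{v_l}$ is positive definite. The set
$\cR$ is open in $C^2(X)$. Every strictly pseudoconvex $C^2$ domain with
closure in the interior of $X$ is some $\Omega_\rho$. Write
$\partial\rho(w)v=\sum\rho_k(w)v_k$ and put
\begin{align*}
 \Phi_\rho(z,w)&=-\rho(w)-\partial\rho(w)(z-w)
   -\frac12\sum_{k,l}\rho_{kl}(w)(z_k-w_k)(z_l-w_l),\\
 D_\rho(z,w)&=|\rho(z)|+|\rho(w)|+|\partial\rho(w)(z-w)|+|z-w|^2.
\end{align*}
Thus $\Phi_\rho$ is the Levi polynomial, and $D_\rho$ vanishes exactly on
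the boundary diagonal $\Sigma_\rho=\{(p,p):p\in\partial\Omega_\rho\}$.
For $p\in\partial\Omega_\rho$, let
\[
 J_\rho(p)=\Bigl(\sum_k|\rho_k(p)|^2\Bigr)
 \det\bigl(L_p|_{\ker\partial\rho(p)}\bigr).
\]

We treat the two kernels together. The symbol $K_\rho$ denotes the
reproducing kernel of the Bergman or Hardy space in $L^2(\mu_\rho)$,
where
\[
 \begin{array}{llll}
 \text{Bergman case:}&\mu_\rho=\text{volume on }\Omega_\rho,
   &\nu=n+1,&\kappa_\rho=J_\rho;\\[3pt]
 \text{Szeg\H{o} case:}&\mu_\rho=\text{surface measure on }\partial\Omega_\rho,
   &\nu=n,&\kappa_\rho=J_\rho/|\nabla\rho|.
 \end{array}
\]

\begin{theorem}\label{thm:main}
Let $\rho\in\cR$. In both cases, $K_\rho$ extends continuously to
$(\ov{\Omega}_\rho\times\ov{\Omega}_\rho)\setminus\Sigma_\rho$ and has
the following properties.
\begin{enumerate}
\item[\textup{(i)}] For every $0<\beta<1/2$,
\begin{align}
 |K_\rho(z,w)|&\le\frac{A}{D_\rho(z,w)^{\nu}},\label{eq:size}\\
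 |K_\rho(z,w)-K_\rho(z',w)|
 &\le\frac{B\,D_\rho(z,z')^\beta}
 {\min\{D_\rho(z,w),D_\rho(z',w)\}^{\nu+\beta}},\label{eq:holder}
\end{align}
with constants $A,B$ that are uniform on a $C^2$ neighborhood of $\rho$.
\item[\textup{(ii)}] Suppose that $\rho_j\to\rho$ in $C^2(X)$, and that
$z_j,w_j\in\Omega_{\rho_j}$ converge to $z,w$. If
$(z,w)\notin\Sigma_\rho$, then $K_{\rho_j}(z_j,w_j)\to K_\rho(z,w)$.
If $(z,w)\in\Sigma_\rho$, then
\begin{equation}\label{eq:asymptotic}
 \Phi_{\rho_j}(z_j,w_j)^\nu\,K_{\rho_j}(z_j,w_j)
 \longrightarrow\frac{(\nu-1)!}{\pi^n}\,\kappa_\rho(z).
\end{equation}
\end{enumerate}
\end{theorem}

For $\rho_j=\rho$, formula \eqref{eq:asymptotic} is the leading term of
the expansions in \cite{Fefferman1974,BoutetSjostrand1976}. There is no
restriction on how the two points approach the boundary. In particular,
the zeros of $K_\rho$ stay away from $\Sigma_\rho$. Letting the domain
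vary gives the Greene--Krantz theorem in $C^2$, and with it a geometric
criterion for the Lu Qi-Keng problem.

\begin{corollary}\label{cor:zeros}
\textup{(a)} If $\rho_0\in\cR$ and $K_{\rho_0}$ has no zeros on
$(\partial\Omega_{\rho_0}\times\partial\Omega_{\rho_0})
\setminus\Sigma_{\rho_0}$, then there is $c>0$ such that
\[
 |K_\rho(z,w)|\ge c\,D_\rho(z,w)^{-\nu},\qquad z,w\in\Omega_\rho,
\]
for all $\rho$ in a $C^2$ neighborhood of $\rho_0$.

\textup{(b)} There is $\varepsilon_n>0$ such that every bounded convex
domain in $\C^n$ with $C^2$ boundary, all of whose principal curvatures
lie in $[1,1+\varepsilon_n]$, is a Lu Qi-Keng domain.
\end{corollary}

The constant $\varepsilon_n$ comes from a compactness argument and is not
explicit. Part (i) of Theorem~\ref{thm:main} also supplies the endpoint
of the theorems of Lanzani and Stein.

\begin{corollary}\label{cor:weak}
The Bergman and Szeg\H{o} projections of a bounded strictly pseudoconvex
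domain with $C^2$ boundary are of weak type $(1,1)$.
\end{corollary}

No weaker H\"older norm can replace the $C^2$ norm in
Theorem~\ref{thm:main}(ii) or Corollary~\ref{cor:zeros}(a). For the ball,
the next theorem answers Boas's problem affirmatively.

\begin{theorem}\label{thm:sharp}
For every $\rho\in\cR$ there is a sequence $\rho_j\in\cR$, bounded in
$C^2(X)$ and converging to $\rho$ in $C^{1,\theta}(X)$ for every
$\theta<1$, such that each $\rho_j-\rho$ is real-analytic and
plurisubharmonic and no $\Omega_{\rho_j}$ is a Lu Qi-Keng domain.
\end{theorem}

The main step is an a priori bound for the constant $B$ in
\eqref{eq:holder}. We do not construct a parametrix. Instead we follow
Simon's proof of the Schauder estimates by blow-up \cite{Simon1997},
using Pinchuk's scaling \cite{Pinchuk1991}. On smooth domains $B$ is
finite. If it were unbounded along a $C^2$-convergent sequence, the
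oscillation of the kernel would converge, after rescaling, to a
nonconstant holomorphic function of slow growth on the Siegel domain.
The reproducing property forces this function to be orthogonal to all
higher derivatives of the model kernel, which is impossible. Passing to
the oscillation means subtracting a large constant, and we must show
that the constant does not disturb the orthogonality. This follows from
an integration by parts of the kind used by Bell \cite{Bell1981}. It
involves only the normal vector, so no modulus of continuity of the Levi
form has to be assumed.

Section~\ref{sec:prelim} contains the geometric estimates and a Liouville
theorem on the model domain. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:main}, the two corollaries in Section~\ref{sec:cor}, and
Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

\section{The Levi polynomial and the scaled domains}\label{sec:prelim}

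In this section and the next, $\rho_0\in\cR$ and $0<\beta<1/2$ are fixed.
The function $\rho$ ranges over an open neighborhood $\cU\subset\cR$ of
$\rho_0$, which we shrink finitely many times. The constants $c,C>0$, and
those implicit in $\asymp$ and $O(\cdot)$, are independent of
$\rho\in\cU$. We usually omit the subscript $\rho$, and we write
$\delta=-\rho$. The functions holomorphic near $\ov\Omega$ are dense in
the Bergman space and in the Hardy space of every bounded strictly
pseudoconvex $C^2$ domain \cite{LanzaniStein2012,LanzaniStein2016}.

Let $\omega_\rho$ be the modulus of continuity of the second derivatives
of $\rho$. Taylor's formula reads
\begin{equation}\label{eq:taylor}
 2\re\Phi(z,w)=\delta(z)+\delta(w)+L_w(z-w)
 +O\bigl(\omega_\rho(|z-w|)\,|z-w|^2\bigr).
\end{equation}
Since $\omega_\rho\le\omega_{\rho_0}+C\|\rho-\rho_0\|_{C^2}$, there is
$r_0>0$ such that
\begin{equation}\label{eq:levi}
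 2\re\Phi(z,w)\ge\delta(z)+\delta(w)+c|z-w|^2
\end{equation}
whenever $|z-w|\le r_0$ and $\dist(w,\partial\Omega)\le r_0$. If in
addition $z,w\in\ov\Omega$, it follows that
\begin{equation}\label{eq:PhiD}
 |\Phi(z,w)|\asymp D(z,w).
\end{equation}
Because $\partial\rho$ is Lipschitz,
\begin{equation}\label{eq:triangle}
 D(z,w)\asymp D(w,z),\qquad D(z,w)\le C\bigl(D(z,x)+D(x,w)\bigr).
\end{equation}
If $p$ is a boundary point nearest to $z\in\ov\Omega$, then
$D(z,p)\asymp\delta(z)$.

For small $r$, the set $\{D(\cdot,w)\le r\}$ is empty or lies in a
polydisc with radius $Cr$ in the complex normal direction and radius
$\sqrt r$ in the other directions. Hence
$\mu\{D(\cdot,w)\le r\}\le Cr^\nu$ for all $r>0$. Summing over dyadic
shells, we obtain for $a>0$
\begin{equation}\label{eq:integrals}
 \int_{D(\cdot,w)>r}\frac{d\mu}{D(\cdot,w)^{\nu+a}}\le C_ar^{-a},
 \qquad
 \int_{D(\cdot,w)\le r}\frac{d\mu}{D(\cdot,w)^{\nu-a}}\le C_ar^{a}.
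\end{equation}

The following construction of peak functions is classical; compare
\cite{Range1986}. We include it for the sake of uniformity in $\rho$.

\begin{lemma}\label{lem:peak}
For each $q\in\partial\Omega$ there is a function $\varphi_q$,
holomorphic and bounded by $C$ on the $c$-neighborhood of $\ov\Omega$,
such that $\varphi_q(x)=\Phi(x,q)+O(|\Phi(x,q)|^2)$ for $|x-q|<c$, and
\begin{equation}\label{eq:peak}
 \re\varphi_q\ge0,\qquad|\varphi_q|\asymp D(\cdot,q)
 \qquad\text{on }\ov\Omega.
\end{equation}
Moreover, for $p,q\in\partial\Omega$ and $x\in\ov\Omega$,
\begin{equation}\label{eq:peak-cont}
 |\varphi_q(x)-\varphi_q(p)|
 \le C\Bigl(D(x,p)+\sqrt{D(x,p)D(p,q)}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=\Phi(\cdot,q)$. Let $0\le\chi\le1$ be a translate of a fixed
cutoff function, equal to $1$ for $|x-q|\le r_0/2$ and supported in
$|x-q|<r_0$. Fix a small $\varepsilon>0$. The set
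$\Omega'=\{\rho_0<\varepsilon\}$ is pseudoconvex, and for small $\cU$
inequality \eqref{eq:levi} gives $\re\Phi\ge c$ on
$\Omega'\cap\operatorname{supp}\bar\partial\chi$. By H\"ormander's
theorem \cite{Hormander1965} and interior estimates, the equation
$\bar\partial v=-\bar\partial\chi/\Phi$ has a solution on $\Omega'$ with
$|v|\le C$ on $\{\rho_0\le\varepsilon/2\}$. Adding a constant, we arrange
that $\re v\ge1$ there. Put
\[
 \varphi_q=(\chi/\Phi+v)^{-1}.
\]
On a ball $|x-q|<r_1$ of fixed radius we have $\chi=1$ and
$|v\Phi|\le1/2$, so $\varphi_q=\Phi/(1+v\Phi)$ is holomorphic there. At
points sufficiently close to $\ov\Omega$ with $|x-q|>r_1/2$, inequality
\eqref{eq:levi} shows that $\chi/\Phi+v$ is holomorphic and bounded, with
real part at least $1$. Also $\re(\chi/\Phi)\ge0$ on
$\ov\Omega\setminus\{q\}$. Together with \eqref{eq:PhiD}, this proves
everything except \eqref{eq:peak-cont}.

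Since $\partial\varphi_q(q)=-\partial\rho(q)$, the Cauchy estimates give
\[
 \varphi_q(x)-\varphi_q(p)
 =-\partial\rho(p)(x-p)+O\bigl(|p-q||x-p|+|x-p|^2\bigr),
\]
which implies \eqref{eq:peak-cont}.
\end{proof}

\begin{lemma}\label{lem:basic}
For $z,w\in\Omega$,
\begin{equation}\label{eq:trivial}
 |K(z,w)|\le C\bigl(\delta(z)\delta(w)\bigr)^{-\nu/2}.
\end{equation}
If $p\in\partial\Omega$ and $h$ is holomorphic near $\ov\Omega$, then
\begin{equation}\label{eq:cancel}
 \Bigl|\int h\,d\mu\Bigr|\le C\int|h(x)|\,|x-p|\,d\mu(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be holomorphic near $\ov\Omega$. If $\delta(z)$ is small, the set
$\{0<\delta<2\delta(z)\}$ contains a polydisc centered at $z$ of volume
$c\,\delta(z)^{n+1}$. Thus
\[
 |h(z)|^2\le C\delta(z)^{-n-1}\int_{0<\delta<2\delta(z)}|h|^2\,dV.
\]
For the Szeg\H{o} case, put
$I(r)=\int_{\delta=r}|h|^2|\nabla\rho|\,d\sigma$, where $\sigma$ is
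surface measure. For small $r$, Green's formula gives
\[
 I(0)-I(r)=\int_{0<\delta<r}|h|^2\Delta\rho\,dV
 +\int_\Omega\min(\delta,r)\,\Delta|h|^2\,dV\ge-C\int_0^rI(s)\,ds.
\]
By Gronwall's inequality, $I(r)\le CI(0)$. In both cases, therefore,
$|h(z)|^2\le C\delta(z)^{-\nu}\|h\|_{L^2(\mu)}^2$ near the boundary, and
the maximum principle extends this to all $z$. Hence
$K(z,z)\le C\delta(z)^{-\nu}$, and \eqref{eq:trivial} follows from the
Cauchy--Schwarz inequality.

Next, the divergence theorem gives
\[
 \int_\Omega h\rho_{\bar k}\,dV=\int_\Omega(h\rho)_{\bar k}\,dV=0,
 \qquad
 \int_{\partial\Omega}h\frac{\rho_{\bar k}}{|\nabla\rho|}\,d\sigma
 =\int_\Omega h_{\bar k}\,dV=0.
\]
Choose $k$ with $|\rho_{\bar k}(p)|\ge c$. After normalization we have in
each case a function $e$ with $\int he\,d\mu=0$ and
$|1-e(x)|\le C|x-p|$. This proves \eqref{eq:cancel}.
\end{proof}

We now describe the model. Write $\zeta=(\zeta',\zeta_n)$ and set
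\[
 \Psi(\zeta,\xi)=\zeta_n+\ov{\xi_n}-\sum_{k<n}\zeta_k\ov{\xi_k},
 \qquad\psi(\zeta)=\Psi(\zeta,\zeta),\qquad U=\{\psi>0\}.
\]
Let $\mu_U$ be volume on $U$ in the Bergman case, and
$d\sigma/|\nabla\psi|$ on $\partial U$ in the Szeg\H{o} case. Then
$\mu_U\{|\zeta_n|\le r\}=Cr^\nu$, and the reproducing kernel of the
Siegel domain $U$ is
\[
 K_U(\zeta,\xi)=\frac{(\nu-1)!}{\pi^n}\,\Psi(\zeta,\xi)^{-\nu}.
\]
Our test functions are
\[
 T_\alpha(\zeta)=(\zeta')^{\alpha'}
 \bigl(\zeta_n+\tfrac12\bigr)^{-\nu-|\alpha|},
 \qquad\alpha=(\alpha',\alpha_n)\in\Z_{\ge0}^n,\quad|\alpha|\ge2.
\]
Since $|\zeta'|^2\le2|\zeta_n|$ on $\ov U$, they satisfy
$|T_\alpha|\le C_\alpha(1+|\zeta_n|)^{-\nu-1}$ there.

\begin{lemma}\label{lem:liouville}
Let $G$ be continuous on $\ov U$ and holomorphic on $U$, with
$|G|\le C(1+|\zeta_n|)^\beta$. If $\int T_\alpha\ov G\,d\mu_U=0$ for all
$|\alpha|\ge2$, then $G$ is constant.
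\end{lemma}

\begin{proof}
Let $\xi_0=(0,1/2)$. The derivative
$\partial_{\bar\xi}^\alpha K_U(\cdot,\xi)$ at $\xi=\xi_0$ equals
$c_\alpha T_\alpha$ for a real constant $c_\alpha$. For $\varepsilon>0$,
the function $G_\varepsilon=(1+\varepsilon\zeta_n)^{-\nu}G$ belongs to
the Bergman or Hardy space of $U$. Differentiating its reproducing
formula gives
\[
 \partial^\alpha G_\varepsilon(\xi_0)
 =c_\alpha\int G_\varepsilon\ov{T_\alpha}\,d\mu_U.
\]
Now $|G_\varepsilon|\le|G|$ and $GT_\alpha$ is integrable. Letting
$\varepsilon\to0$, we find that $\partial^\alpha G(\xi_0)=0$ for all
$|\alpha|\ge2$. Thus $G$ is affine. For every $\zeta\in U$ we have
$G(\sqrt r\,\zeta',r\zeta_n)=O(r^\beta)$ as $r\to\infty$. Since
$\beta<1/2$, the linear part of $G$ vanishes.
\end{proof}

Suppose that $\rho_j\to\rho$ in $\cU$, that $p_j\in\partial\Omega_j$
converge to $p$, and that $0<t_j\to0$. A subscript $j$ refers to
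$\rho_j$. Choose linear maps $\ell_j:\C^n\to\C^{n-1}$ that satisfy
$|\ell_jv|^2=L_{j,p_j}(v)$ on $\ker\partial\rho_j(p_j)$ and vanish on its
orthogonal complement. With $\varphi_{p_j}$ taken for $\rho_j$, define
\begin{equation}\label{eq:scaling}
 \zeta=\Lambda_j(x)
 =\bigl(t_j^{-1/2}\ell_j(x-p_j),\ t_j^{-1}\varphi_{p_j}(x)\bigr).
\end{equation}
This map is injective on a ball of fixed radius about $p_j$. The image of
that ball contains any given compact set when $j$ is large, and
$\Lambda_j^{-1}$ denotes the inverse with values in the ball. By
\eqref{eq:peak},
\begin{equation}\label{eq:scaled-size}
 \re\zeta_n\ge0,\qquad|\zeta_n|\asymp D_j(x,p_j)/t_j,\qquad
 |\zeta'|^2\le C|\zeta_n|\qquad(x\in\ov\Omega_j).
\end{equation}
In particular, the points of $\ov\Omega_j$ that are mapped into a fixed
compact set eventually lie in the ball. It also follows that
$T_\alpha\circ\Lambda_j$ is holomorphic near $\ov\Omega_j$ and that
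\begin{equation}\label{eq:test}
 |T_\alpha\circ\Lambda_j|
 \le C_\alpha\bigl(1+D_j(\cdot,p_j)/t_j\bigr)^{-\nu-1}
 \qquad\text{on }\ov\Omega_j.
\end{equation}

\begin{lemma}\label{lem:scaling}
On compact sets, $t_j^{-1}\delta_j\circ\Lambda_j^{-1}\to\psi$ in $C^2$,
and
\begin{equation}\label{eq:Phi-limit}
 t_j^{-1}\Phi_j(\Lambda_j^{-1}\zeta,\Lambda_j^{-1}\xi)
 \longrightarrow\Psi(\zeta,\xi)
\end{equation}
uniformly. Moreover,
$t_j^{-\nu}(\Lambda_j)_*\mu_j\to\kappa_\rho(p)^{-1}\mu_U$ when tested
against compactly supported continuous functions.
\end{lemma}

\begin{proof}
Use the coordinates $y=(\ell_j(x-p_j),\varphi_{p_j}(x))$ near $p_j$. By
\eqref{eq:taylor} and Lemma~\ref{lem:peak}, the Taylor polynomial of
$\delta_j$ of order two is $2\re y_n-|y'|^2$ plus quadratic terms, with
bounded coefficients, that contain a factor $y_n$ or $\ov{y_n}$. The
second derivatives of the $\delta_j$ are equicontinuous. Substituting
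$y=(\sqrt{t_j}\,\zeta',t_j\zeta_n)$ and dividing by $t_j$ proves the
first assertion.

For bounded $\zeta,\xi$, the vector
$\Lambda_j^{-1}\zeta-\Lambda_j^{-1}\xi$ is $O(\sqrt{t_j})$, and its
complex normal component at $p_j$ is $O(t_j)$. By \eqref{eq:taylor},
twice the real part of the left side of \eqref{eq:Phi-limit} tends to
\[
 \psi(\zeta)+\psi(\xi)+|\zeta'-\xi'|^2=2\re\Psi(\zeta,\xi).
\]
Both sides of \eqref{eq:Phi-limit} are holomorphic in $\zeta$ and real at
$\zeta=\xi$, so \eqref{eq:Phi-limit} follows.

Finally,
$t_j^{n+1}|\det\Lambda_j'|^2\circ\Lambda_j^{-1}\to J_\rho(p)$ uniformly
on compact sets. This proves the last assertion in the Bergman case. In
the Szeg\H{o} case, $d\sigma/|\nabla\rho_j|$ is the quotient of $dV$ by
$d\rho_j$. The assertion then follows from the same limit and the $C^1$
convergence of $t_j^{-1}\delta_j\circ\Lambda_j^{-1}$.
\end{proof}

The next lemma will be applied both to the scaled domains and to the
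original ones. The functions in it need only be defined on each compact
set for large $j$.

\begin{lemma}\label{lem:compact}
Let $V\subset\C^n$ be open, let $r_j\to r$ in $C^1_{\mathrm{loc}}(V)$,
and assume that $dr\ne0$ on $\{r=0\}$. Let $G_j$ be continuous on
$\{r_j\ge0\}$, holomorphic on $\{r_j>0\}$, and uniformly bounded on
compact subsets of $V$. Suppose that
\[
 \limsup_j|G_j(\zeta_j)-G_j(\xi_j)|\le e(\zeta,\xi)
\]
whenever $\zeta_j,\xi_j\in\{r_j\ge0\}$ converge to $\zeta,\xi\in V$, where
$e$ is continuous and $e(\zeta,\zeta)=0$ on $\{r=0\}$. Then there is a
function $G$, continuous on $\{r\ge0\}$ and holomorphic on $\{r>0\}$,
such that along a subsequence $G_j(\zeta_j)\to G(\zeta)$ for all such
sequences $\zeta_j$. If positive measures $m_j$ on $\{r_j\ge0\}$ converge
to $m$ against $C_c(V)$, then $\ov{G_j}\,m_j\to\ov G\,m$ in the same
sense.
\end{lemma}

\begin{proof}
Montel's theorem gives a locally uniform limit $G$ on $\{r>0\}$. It
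satisfies $|G(\zeta)-G(\xi)|\le e(\zeta,\xi)$ and therefore extends
continuously to $\{r\ge0\}$. If $\zeta_j\to\zeta$ and $r(\zeta)=0$, then
$\limsup|G_j(\zeta_j)-G(\xi)|\le e(\zeta,\xi)$ for every interior point
$\xi$, and we let $\xi\to\zeta$. For the last assertion, extend $G$
continuously to $V$. On the part of $\{r_j\ge0\}$ in any fixed compact
set, $G_j-G$ then tends to zero uniformly.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

For $\rho\in\cU$ of class $C^\infty$, let $A(\rho)$ and $B(\rho)$ be the
smallest constants for which \eqref{eq:size} and \eqref{eq:holder} hold.
The smooth theory is used only to see that they are finite.

\begin{lemma}\label{lem:apriori}
For smooth $\rho\in\cU$, the constants $A(\rho)$ and $B(\rho)$ are
finite. There is $\eta_0>0$, independent of $\rho$, such that
\begin{equation}\label{eq:interpolation}
 A(\rho)\le C\eta^\beta B(\rho)+C\eta^{-\nu},\qquad0<\eta\le\eta_0.
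\end{equation}
\end{lemma}

\begin{proof}
By \cite{Kerzman1972,Fefferman1974,BoutetSjostrand1976}, $K$ is smooth on
$(\ov\Omega\times\ov\Omega)\setminus\Sigma$, and near $\Sigma$ it has the
form
\[
 K=a_1\Theta^{-\nu}+a_2\log\Theta,\qquad\Theta=\Phi+O(|z-w|^3),
\]
with $a_1,a_2,\Theta$ smooth up to the boundary. In this paragraph only,
constants may depend on $\rho$. By \eqref{eq:levi} and \eqref{eq:PhiD},
$\re\Theta\ge0$ and $|\Theta|\asymp D$ near $\Sigma$, so
$A(\rho)<\infty$. Put $t=D(z,z')$ and $s=\min\{D(z,w),D(z',w)\}$. For
$t\ge cs$, estimate \eqref{eq:holder} follows from \eqref{eq:size}. For
$t<cs$, the relation $d_z\Theta=-\partial\rho(z)+O(|z-w|)$ and Taylor's
formula give $|\Theta(z,w)-\Theta(z',w)|\le C\sqrt{ts}$. Since
$|z-z'|\le\sqrt t$, we obtain
$|K(z,w)-K(z',w)|\le C(t/s)^{1/2}s^{-\nu}$. Hence $B(\rho)<\infty$.

To prove \eqref{eq:interpolation}, let $s=D(z,w)$. If
$\delta(z)\ge\eta s$, put $z^*=z$. Otherwise move $z$ along the inner
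normal to a point $z^*$ with $\delta(z^*)=\eta s$; then
$D(z,z^*)\le C\eta s$. Define $w^*$ in the same way. For small $\eta_0$,
\eqref{eq:triangle} shows that $D(z^*,w)\asymp D(z^*,w^*)\asymp s$. By
Hermitian symmetry, \eqref{eq:holder} applies in each variable, and so
\[
 |K(z,w)-K(z^*,w^*)|\le CB(\rho)\eta^\beta s^{-\nu}.
\]
Finally, $|K(z^*,w^*)|\le C(\eta s)^{-\nu}$ by \eqref{eq:trivial}.
\end{proof}

\begin{proposition}\label{prop:uniform}
If $\cU$ is sufficiently small, then $A(\rho)+B(\rho)\le C$ for all
smooth $\rho\in\cU$.
\end{proposition}

\begin{proof}
By \eqref{eq:interpolation} it suffices to bound $B$. Suppose that there
are smooth $\rho_j\to\rho_0$ with $B_j=B(\rho_j)\to\infty$. Since $\eta$
in \eqref{eq:interpolation} is arbitrary, $A(\rho_j)/B_j\to0$. We pass to
subsequences freely and omit the index $j$ from most symbols.

\smallskip
\emph{Step 1: the limit function.} Choose $z,z',w\in\Omega_j$ such that,
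with
\[
 t=D(z,z'),\qquad s=D(z,w)\le D(z',w),\qquad\tau=t/s,
\]
we have $|K(z,w)-K(z',w)|\ge\frac12B_j\tau^\beta s^{-\nu}$. The left side
is at most $2A(\rho_j)s^{-\nu}$, so $\tau\to0$. Since $s\le C$, also
$t\le C\tau\to0$. Define
\[
 f=\frac{s^\nu}{B_j}K(\cdot,w),\qquad g=\tau^{-\beta}\bigl(f-f(z)\bigr).
\]
For large $j$,
\begin{equation}\label{eq:fg}
 |f|\le\bigl(s/D(\cdot,w)\bigr)^\nu,\qquad|f(z)|\le1,\qquad
 g(z)=0,\qquad|g(z')|\ge\tfrac12.
\end{equation}

Let $p$ be a boundary point nearest to $z$. By \eqref{eq:triangle},
$D(z,p)+D(z',p)\le Ct$ and $D(w,p)\asymp s$. Fix $c_1>0$ so small that
$D(\cdot,w)\asymp s$ on
\[
 E=\{x\in\ov\Omega_j:D(x,p)\le c_1s\}.
\]
The definition of $B_j$ gives, for $x,x'\in E$,
\begin{equation}\label{eq:g}
 |g(x)-g(x')|\le C\bigl(D(x,x')/t\bigr)^\beta,\qquad
 |g(x)|\le C\bigl(1+D(x,p)/t\bigr)^\beta.
\end{equation}
Let $\Lambda$ be the map \eqref{eq:scaling} with center $p$ and scale
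$t$. By \eqref{eq:g}, \eqref{eq:PhiD} and \eqref{eq:Phi-limit},
Lemma~\ref{lem:compact} applies to $g\circ\Lambda^{-1}$ with
$e=C|\Psi|^\beta$. The limit $G$ is continuous on $\ov U$ and holomorphic
on $U$, and $|G|\le C(1+|\zeta_n|)^\beta$ by \eqref{eq:scaled-size}. The
points $\Lambda z$ and $\Lambda z'$ remain bounded. Hence \eqref{eq:fg}
shows that $G$ is not constant.

\smallskip
\emph{Step 2: approximate orthogonality.} The test functions must be
damped near $w$, where $f$ is large. Let $q$ be a boundary point nearest
to $w$, and put
\[
 M=\frac{\varphi_q+\delta(w)}{\varphi_q+\delta(w)+s}.
\]
By \eqref{eq:peak} and \eqref{eq:triangle}, the numerator has nonnegative
real part on $\ov\Omega_j$, and its modulus is comparable to
$D(\cdot,w)$. Therefore $M$ is holomorphic near $\ov\Omega_j$, and
\begin{equation}\label{eq:M}
 |M|\le\min\{1,\,CD(\cdot,w)/s\},\qquad|M(p)|\ge c.
\end{equation}
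Moreover, $|M(x)-M(p)|\le|\varphi_q(x)-\varphi_q(p)|/s$ and
$D(p,q)\le Cs$. For fixed $R$, \eqref{eq:peak-cont} thus gives
$M(x)-M(p)=O(\sqrt\tau)$ on $\{D(x,p)\le Rt\}$. We may assume that
$M(p)\to M_0\ne0$.

Fix $\alpha$ with $|\alpha|\ge2$, and let
$h=M\cdot(T_\alpha\circ\Lambda)$. By \eqref{eq:test},
$|h(w)|\le C\tau^{\nu+1}$. By \eqref{eq:cancel}, \eqref{eq:test} and
\eqref{eq:integrals},
\[
 \Bigl|\int h\,d\mu\Bigr|
 \le C\int\frac{D(x,p)^{1/2}}{(1+D(x,p)/t)^{\nu+1}}\,d\mu(x)
 \le Ct^{\nu+1/2}.
\]
The reproducing property now yields
\begin{equation}\label{eq:orthogonal}
 \begin{aligned}
 t^{-\nu}\int h\ov g\,d\mu
 &=\tau^{-\beta}t^{-\nu}
   \Bigl(\frac{s^\nu h(w)}{B_j}-\ov{f(z)}\int h\,d\mu\Bigr)\\
 &=O\bigl(\tau^{1-\beta}+\tau^{-\beta}t^{1/2}\bigr)
 =O(\tau^{1/2-\beta})\longrightarrow0.
 \end{aligned}
\end{equation}

\smallskip
\emph{Step 3: passage to the limit.} By \eqref{eq:fg} and \eqref{eq:M},
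\[
 |Mg|\le C\tau^{-\beta}
 \Bigl(1+\bigl(s/D(\cdot,w)\bigr)^{\nu-1}
 \mathbf 1_{\{D(\cdot,w)\le s\}}\Bigr).
\]
Outside $E$ we have
$|T_\alpha\circ\Lambda|\le C(t/D(\cdot,p))^{\nu+1}\le C\tau^{\nu+1}$. The
two estimates in \eqref{eq:integrals}, with $a=1$, give
\[
 t^{-\nu}\int_{\ov\Omega_j\setminus E}|hg|\,d\mu
 \le C\tau^{-\beta}t^{-\nu}
 \Bigl(\frac{t^{\nu+1}}s+\tau^{\nu+1}s^\nu\Bigr)\le C\tau^{1-\beta}.
\]
For $R\ge1$, estimates \eqref{eq:g}, \eqref{eq:test} and
\eqref{eq:integrals} give
\[
 t^{-\nu}\int_{E\cap\{D(\cdot,p)>Rt\}}|hg|\,d\mu\le CR^{\beta-1}.
\]
Thus the tails of the integral in \eqref{eq:orthogonal} are uniformly
small in the variable $\zeta=\Lambda x$. On bounded sets we apply
Lemmas~\ref{lem:scaling} and~\ref{lem:compact}. Since $M_0\ne0$, we
conclude that
\[
 \int T_\alpha\ov G\,d\mu_U=0,\qquad|\alpha|\ge2.
\]
By Lemma~\ref{lem:liouville}, $G$ is constant. This contradicts Step~1.
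\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove convergence in the interior. Let $\rho_j\to\rho$ in $\cU$,
and suppose that the kernels $K_j$ are continuous off $\Sigma_j$ and
satisfy \eqref{eq:size} and \eqref{eq:holder} with fixed constants. Fix
$w\in\Omega_\rho$. By Lemma~\ref{lem:compact}, every subsequence of
$K_j(\cdot,w)$ has a further subsequence with a limit $F$ that is
holomorphic on $\Omega_\rho$ and continuous on its closure. Since
$\mu_j\to\mu_\rho$, the same lemma gives
\[
 \int h\ov F\,d\mu_\rho=h(w)
\]
for every $h$ holomorphic near $\ov\Omega_\rho$. These functions are
dense, so $F=K_\rho(\cdot,w)$. By Montel's theorem, $K_j\to K_\rho$
locally uniformly on $\Omega_\rho\times\Omega_\rho$.

Every $\rho\in\cU$ is a $C^2$ limit of smooth functions. The preceding
paragraph and Proposition~\ref{prop:uniform} therefore prove
\eqref{eq:size} and \eqref{eq:holder} at interior points, with constants
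uniform on $\cU$.

Let $(z_j,w_j)$ be interior pairs tending to $(z,w)\notin\Sigma_\rho$. If
$z$ is a boundary point, replace $z_j$ by a fixed interior point $z^*$
near $z$. By \eqref{eq:holder}, this changes $K_\rho(z_j,w_j)$ by at most
$C_{z,w}D_\rho(z,z^*)^\beta+o(1)$, and $D_\rho(z,z^*)\to0$ as $z^*\to z$.
Do the same with $w_j$ if $w$ is a boundary point. The modified sequence
converges, so $K_\rho(z_j,w_j)$ is a Cauchy sequence. This gives the
continuous extension and proves (i).

Now let $\rho_j\to\rho$ as in (ii); we may take $\rho_0=\rho$. By (i), the
first paragraph applies. If $(z,w)\notin\Sigma_\rho$, the same
replacement of boundary points by interior points gives
$K_j(z_j,w_j)\to K_\rho(z,w)$.

It remains to treat $z=w=p\in\partial\Omega_\rho$. Let
$t_j=D_j(z_j,w_j)$, let $p_j$ be a boundary point nearest to $w_j$, and
put
\[
 \widetilde K_j(\zeta,\xi)=\kappa_\rho(p)^{-1}t_j^\nu
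 K_j(\Lambda_j^{-1}\zeta,\Lambda_j^{-1}\xi).
\]
Fix $\xi\in U$. Since $\delta_j(\Lambda_j^{-1}\xi)/t_j\to\psi(\xi)>0$,
estimate \eqref{eq:size} shows that
$t_j^\nu K_j(\cdot,\Lambda_j^{-1}\xi)$ is uniformly bounded on all of
$\ov\Omega_j$. By \eqref{eq:holder}, Lemma~\ref{lem:compact} applies to
$\widetilde K_j(\cdot,\xi)$, and any limit $F$ satisfies
$|F|\le C|\Psi(\cdot,\xi)|^{-\nu}$. Apply the reproducing formula to
$T_\alpha\circ\Lambda_j$ at the point $\Lambda_j^{-1}\xi$. By
\eqref{eq:test} and \eqref{eq:integrals}, the set
$\{D_j(\cdot,p_j)>Rt_j\}$ contributes $O(1/R)$. In the limit,
\[
 \int T_\alpha\ov F\,d\mu_U=T_\alpha(\xi)
 =\int T_\alpha\ov{K_U(\cdot,\xi)}\,d\mu_U,\qquad|\alpha|\ge2.
\]
The bounded function $F-K_U(\cdot,\xi)$ is constant by
Lemma~\ref{lem:liouville}. It tends to zero along the positive
$\zeta_n$-axis, so it vanishes. Hence $\widetilde K_j\to K_U$ locally
uniformly on $U\times U$.

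The points $\Lambda_jz_j$ and $\Lambda_jw_j$ are bounded. Take any
subsequence along which they converge to $\zeta,\xi\in\ov U$. Then
\[
 t_j^{-1}\Phi_j(z_j,w_j)\longrightarrow\Psi(\zeta,\xi),
\]
and this limit is nonzero by \eqref{eq:PhiD} and the choice of $t_j$. If
$\zeta\in\partial U$, replacing $\Lambda_jz_j$ by a fixed point
$\zeta^*\in U$ near $\zeta$ changes $\widetilde K_j$ by at most
$C|\Psi(\zeta,\zeta^*)|^\beta+o(1)$. The second variable is handled in
the same way. Consequently
$\widetilde K_j(\Lambda_jz_j,\Lambda_jw_j)\to K_U(\zeta,\xi)$, and
\[
 \Phi_j(z_j,w_j)^\nu K_j(z_j,w_j)\longrightarrow
 \kappa_\rho(p)\Psi(\zeta,\xi)^\nu K_U(\zeta,\xi)
 =\frac{(\nu-1)!}{\pi^n}\kappa_\rho(p).
\]
The limit does not depend on the subsequence, which proves
\eqref{eq:asymptotic}.
\end{proof}

\section{Proofs of Corollaries~\ref{cor:zeros} and~\ref{cor:weak}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
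(a) Write $\Omega=\Omega_{\rho_0}$ and $K=K_{\rho_0}$, and let
$w\in\partial\Omega$. By \eqref{eq:asymptotic} and continuity,
$|K(z,w)|\to\infty$ as $z\to w$. By hypothesis, $K(\cdot,w)$ does not
vanish at the other boundary points. Its zero set in $\Omega$ is thus
compact, and hence empty because $n\ge2$. By symmetry, for $w\in\Omega$
the function $K(\cdot,w)$ has no zeros on $\partial\Omega$, and so it has
none in $\Omega$. Therefore $K$ is zero-free on
$(\ov\Omega\times\ov\Omega)\setminus\Sigma_{\rho_0}$.

If the assertion failed, there would be $\rho_j\to\rho_0$ and convergent
sequences $z_j,w_j\in\Omega_j$ with $D_j(z_j,w_j)^\nu K_j(z_j,w_j)\to0$.
In view of \eqref{eq:PhiD}, both cases of Theorem~\ref{thm:main}(ii)
exclude this.

(b) Take $X=\{|z|\le2\}$ and $\rho_0=|z|^2-1$. The Bergman kernel
$n!\pi^{-n}(1-\langle z,w\rangle)^{-n-1}$ of the ball satisfies the
hypothesis of (a). It suffices to show that a translate of a convex
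domain $\Omega$ with principal curvatures in $[1,1+\varepsilon]$ has a
defining function that is $C^2$-close to $\rho_0$.

By Blaschke's rolling theorem, $\Omega$ contains a ball of radius
$1/(1+\varepsilon)$ and lies in a ball of radius $1$. Center the first
ball at the origin. Then $|x|=1+O(\varepsilon)$ on $\partial\Omega$. The
outer unit normal $N$ satisfies $N(x)\cdot x\ge1/(1+\varepsilon)$, so
$N(x)=x+O(\sqrt\varepsilon)$.

Let $m$ be the Minkowski functional of $\Omega$. At $x\in\partial\Omega$
we have $\nabla m=N/(N\cdot x)$. The real Hessian of $m$ annihilates $x$,
and on the tangent space it is $|\nabla m|$ times the second fundamental
form. Hence $m(x)-|x|$ and its first two derivatives are
$O(\sqrt\varepsilon)$ on $\partial\Omega$. By homogeneity the same is true
for $1/4\le|x|\le2$. Fix a smooth $\chi$ equal to $0$ for $|z|\le1/4$ and
to $1$ for $|z|\ge1/2$. Then
\[
 \rho=|z|^2-1+\chi\cdot(m^2-|z|^2)
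\]
defines $\Omega$, and $\|\rho-\rho_0\|_{C^2}=O(\sqrt\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
Let $Y=\Omega$ in the Bergman case and $Y=\partial\Omega$ in the
Szeg\H{o} case. The function
\[
 D_0(z,w)=|\partial\rho(w)(z-w)|+|z-w|^2
\]
is comparable to a quasi-metric on $Y$. For $0<r<1$, the ball of radius
$r$ about $w$ has measure comparable to
$r^{n+1}/(r+|\partial\rho(w)|^2)$ in the first case and to $r^n$ in the
second. Thus $Y$ is a space of homogeneous type.

Each projection is bounded on $L^2(\mu)$ and, off the support of the
function to which it is applied, is given by integration against $K$. In
the Szeg\H{o} case this follows by taking boundary limits, since $K$ is
continuous off $\Sigma$.

Let $w,w'\in Y$ and $t=D(w,w')$. Taylor's formula gives
$|\delta(w)-\delta(w')|\le CD_0(w,w')$, so
$t\asymp\delta(w)+D_0(w,w')$. If $C_1$ is large and
$D_0(z,w)\ge C_1D_0(w,w')$, it follows that
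$D(z,w')\asymp D(z,w)\ge ct$. By \eqref{eq:holder} and
\eqref{eq:integrals},
\[
 \int_{D_0(z,w)\ge C_1D_0(w,w')}|K(z,w)-K(z,w')|\,d\mu(z)
 \le C\int_{D(z,w)\ge ct}\frac{t^\beta\,d\mu(z)}{D(z,w)^{\nu+\beta}}
 \le C.
\]
This is H\"ormander's condition. The Calder\'on--Zygmund theorem on
spaces of homogeneous type \cite[Chapter~III]{CoifmanWeiss1971} gives
weak type $(1,1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

In this section all kernels are Bergman kernels. We first find a model
domain whose kernel has zeros. For $b>1$, put
\[
 Q_b(\zeta')=|\zeta'|^2+b\log(1+|\zeta'|^2),\qquad
 U_b=\{2\re\zeta_n>Q_b(\zeta')\}\subset U.
\]

\begin{proposition}\label{prop:model}
The functions $T_\alpha$, $|\alpha|\ge2$, span a dense subspace of
$A^2(U_b)$. For large $b$, the Bergman kernel of $U_b$ has zeros.
\end{proposition}

\begin{proof}
Expand in powers of $\zeta'$ and apply the Paley--Wiener theorem in
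$\zeta_n$. This exhibits $A^2(U_b)$ as the orthogonal sum, over
$\alpha'\in\Z_{\ge0}^{n-1}$, of the spaces of functions
\[
 F=(\zeta')^{\alpha'}\int_0^\infty g(x)e^{-x\zeta_n}\,dx,\qquad
 \|F\|^2=\pi\int_0^\infty|g(x)|^2\,\frac{m_{\alpha'}(x)}x\,dx<\infty,
\]
where
$m_{\alpha'}(x)=\int_{\C^{n-1}}|(\zeta')^{\alpha'}|^2e^{-xQ_b}\,dV$.
Since $|\zeta'|^2\le Q_b\le(1+b)|\zeta'|^2$, the function
$m_{\alpha'}(x)$ is comparable to $x^{1-n-|\alpha'|}$.

The function $T_\alpha$ corresponds to a multiple of
$x^{n+|\alpha|}e^{-x/2}$. If $F$ is orthogonal to $T_{(\alpha',k)}$ for
all $k\ge2$, then the Laplace transform of
$x^{n+|\alpha'|+1}m_{\alpha'}(x)g(x)$, which is holomorphic in the right
half-plane, vanishes to infinite order at $1/2$. Hence $g=0$, and the
density follows.

The same decomposition gives
\[
 K_{U_b}\bigl((0,\zeta_n),(0,\xi_n)\bigr)
 =\frac1\pi\int_0^\infty\frac{x}{m_0(x)}
 e^{-x(\zeta_n+\ov{\xi_n})}\,dx.
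\]
Here $\zeta_n+\ov{\xi_n}$ takes every value in the right half-plane. Write
it as $b(\lambda+\log b)$ with $\re\lambda>-\log b$, and substitute
$x=y/b$ and $\zeta'=\sqrt b\,u$. The kernel becomes
$\pi^{-1}b^{-n-1}E_b(\lambda)$, where
\[
 E_b(\lambda)=\int_0^\infty\frac{ye^{-y\lambda}}{I_b(y)}\,dy,\qquad
 I_b(y)=\int_{\C^{n-1}}\frac{e^{-y|u|^2}}{(b^{-1}+|u|^2)^y}\,dV(u).
\]
As $b\to\infty$, $I_b(y)$ increases to a limit $I_\infty(y)$, which is
finite exactly when $y<n-1$. On any compact set of $\lambda$, the
integrand for one large value of $b$ is an integrable majorant for all
larger values. Thus $E_b$ converges locally uniformly on $\C$ to
\[
 E_\infty(\lambda)=\int_0^{n-1}\frac{ye^{-y\lambda}}{I_\infty(y)}\,dy.
\]
This is an entire function of exponential type, positive on $\R$. If it
had no zeros, it would be $e^{a_1\lambda+a_0}$ with $a_1$ real, by
Hadamard's theorem. But $E_\infty$ tends to zero along the imaginary axis,
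by the Riemann--Lebesgue lemma. So $E_\infty$ has a zero, and by
Hurwitz's theorem so does $E_b$ for large $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix $b$ as in Proposition~\ref{prop:model}, a point
$p\in\partial\Omega_\rho$, and a sequence $t_j\downarrow0$. Let
$\Lambda_j$ be the maps \eqref{eq:scaling} for the \emph{fixed} function
$\rho$, with center $p$, scale $t_j$, and a fixed linear map $\ell$. Put
\[
 \rho_j(x)=\rho(x)+bt_j\log\bigl(1+|\ell(x-p)|^2/t_j\bigr).
\]
The added term is nonnegative, real-analytic and plurisubharmonic. It
tends to zero uniformly, its gradient is $O(\sqrt{t_j})$, and its Hessian
is bounded. Hence $\rho_j\in\cR$ for large $j$, and $\rho_j\to\rho$ in
every $C^{1,\theta}$ with $\theta<1$. Moreover,
$\Omega_j\subset\Omega_\rho$, and by Lemma~\ref{lem:scaling},
\begin{equation}\label{eq:model-limit}
 -t_j^{-1}\rho_j\circ\Lambda_j^{-1}\longrightarrow
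 2\re\zeta_n-Q_b(\zeta')
\end{equation}
uniformly on compact sets.

By \eqref{eq:model-limit} and the mean value inequality, the functions
\[
 \widetilde K_j(\zeta,\xi)=J_\rho(p)^{-1}t_j^{n+1}
 K_{\Omega_j}(\Lambda_j^{-1}\zeta,\Lambda_j^{-1}\xi)
\]
are uniformly bounded on compact subsets of $U_b\times U_b$. Fix
$\xi\in U_b$ and put $w_j=\Lambda_j^{-1}\xi$. Since
\[
 \|K_{\Omega_j}(\cdot,w_j)\|_{L^2}^2=K_{\Omega_j}(w_j,w_j)
 \le Ct_j^{-n-1},
\]
any subsequential limit $F$ of $\widetilde K_j(\cdot,\xi)$ lies in
$A^2(U_b)$. Consider the reproducing formula
\[
 T_\alpha(\xi)=\int_{\Omega_j}(T_\alpha\circ\Lambda_j)\,
 \ov{K_{\Omega_j}(\cdot,w_j)}\,dV.
\]
For compact $S\subset U_b$, the integral over $\Lambda_j^{-1}S$ tends to
$\int_ST_\alpha\ov F\,dV$. By the Cauchy--Schwarz inequality,
\eqref{eq:test} and \eqref{eq:model-limit}, the modulus of the remaining
part has upper limit at most $C\|T_\alpha\|_{L^2(U_b\setminus S)}$.
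Exhausting $U_b$, we obtain
\[
 T_\alpha(\xi)=\int_{U_b}T_\alpha\ov F\,dV,\qquad|\alpha|\ge2.
\]
The density in Proposition~\ref{prop:model} gives $F=K_{U_b}(\cdot,\xi)$.
Thus $\widetilde K_j(\cdot,\xi)\to K_{U_b}(\cdot,\xi)$ locally uniformly.

Choose $\xi$ so that $K_{U_b}(\cdot,\xi)$ has a zero. This function is not
identically zero, because $T_{(0,2)}(\xi)\ne0$. By Hurwitz's theorem,
$K_{\Omega_j}$ has zeros for all large $j$. Discarding finitely many terms
of the sequence completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bell1981}
S. R. Bell, \emph{Biholomorphic mappings and the $\bar\partial$-problem},
Ann. of Math. (2) \textbf{114} (1981), 103--113.

\bibitem{Boas1996}
H. P. Boas, \emph{The Lu Qi-Keng conjecture fails generically},
Proc. Amer. Math. Soc. \textbf{124} (1996), 2021--2027.

\bibitem{Boas2000}
H. P. Boas, \emph{Lu Qi-Keng's problem},
J. Korean Math. Soc. \textbf{37} (2000), 253--267.

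\bibitem{BoasFuStraube1999}
H. P. Boas, S. Fu, and E. J. Straube,
\emph{The Bergman kernel function: explicit formulas and zeroes},
Proc. Amer. Math. Soc. \textbf{127} (1999), 805--811.

\bibitem{BoutetSjostrand1976}
L. Boutet de Monvel and J. Sj\"ostrand,
\emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}},
Ast\'erisque \textbf{34--35} (1976), 123--164.

\bibitem{CoifmanWeiss1971}
R. R. Coifman and G. Weiss,
\emph{Analyse harmonique non-commutative sur certains espaces homog\`enes},
Lecture Notes in Math. 242, Springer, 1971.

\bibitem{DengFu2026}
G. Deng and Q. Fu,
\emph{Bergman kernel zeros on rational Hartogs triangles},
arXiv:2611.07480.

\bibitem{EdholmMathew2026}
L. D. Edholm and V. T. Mathew,
\emph{Arithmetic properties and zeros of the Bergman kernel on a class of
quotient domains}, Math. Z. \textbf{313} (2026); arXiv:2505.20489.

\bibitem{Fefferman1974}
C. Fefferman,
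\emph{The Bergman kernel and biholomorphic mappings of pseudoconvex
domains}, Invent. Math. \textbf{26} (1974), 1--65.

\bibitem{Fu2026}
Q. Fu, \emph{Bergman kernel zeros on generalized Hartogs triangles},
arXiv:2611.15406.

\bibitem{GreeneKrantz1981}
R. E. Greene and S. G. Krantz,
\emph{Stability properties of the Bergman kernel and curvature properties
of bounded domains}, Recent developments in several complex variables,
Princeton Univ. Press, 1981, 179--198.

\bibitem{GreeneKrantz1982}
R. E. Greene and S. G. Krantz,
\emph{Deformation of complex structures, estimates for the $\bar\partial$
equation, and stability of the Bergman kernel},
Adv. Math. \textbf{43} (1982), 1--86.

\bibitem{Hormander1965}
L. H\"ormander,
\emph{$L^2$ estimates and existence theorems for the $\bar\partial$
operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem{Kerzman1972}
N. Kerzman,
\emph{The Bergman kernel function. Differentiability at the boundary},
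Math. Ann. \textbf{195} (1972), 149--158.

\bibitem{LanzaniStein2012}
L. Lanzani and E. M. Stein,
\emph{The Bergman projection in $L^p$ for domains with minimal
smoothness}, Illinois J. Math. \textbf{56} (2012), 127--154.

\bibitem{LanzaniStein2016}
L. Lanzani and E. M. Stein,
\emph{Hardy spaces of holomorphic functions for domains in $\C^n$ with
minimal smoothness}, Harmonic analysis, partial differential equations,
complex analysis, Banach spaces, and operator theory, Vol.~1, Springer,
2016.

\bibitem{LanzaniStein2017}
L. Lanzani and E. M. Stein,
\emph{The Cauchy--Szeg\H{o} projection for domains in $\C^n$ with minimal
smoothness}, Duke Math. J. \textbf{166} (2017), 125--176.

\bibitem{Ligocka1984}
E. Ligocka,
\emph{The H\"older continuity of the Bergman projection and proper
holomorphic mappings}, Studia Math. \textbf{80} (1984), 89--107.

\bibitem{Lu1966}
Q.-K. Lu, \emph{On Kaehler manifolds with constant curvature},
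Chinese Math.--Acta \textbf{8} (1966), 283--298.

\bibitem{Pinchuk1991}
S. Pinchuk, \emph{The scaling method and holomorphic mappings},
Proc. Sympos. Pure Math. \textbf{52}, Part~1, Amer. Math. Soc., 1991,
151--161.

\bibitem{Range1986}
R. M. Range,
\emph{Holomorphic functions and integral representations in several
complex variables}, Springer, 1986.

\bibitem{Shi2023}
Z. Shi, \emph{Boundary regularity of Bergman kernel in H\"older space},
Pacific J. Math. \textbf{324} (2023).

\bibitem{Simon1997}
L. Simon, \emph{Schauder estimates by scaling},
Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem{StockdaleWagner2022}
C. B. Stockdale and N. A. Wagner,
\emph{Weighted endpoint bounds for the Bergman and Cauchy--Szeg\H{o}
projections on domains with near minimal smoothness},
Indiana Univ. Math. J. \textbf{71} (2022).

\end{thebibliography}

\end{document}
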